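\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}^1}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\ov}[1]{\overline{#1}}
\newcommand{\vstop}{v_{\mathrm{stop}}}
\newcommand{\mat}[4]{\left(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\right)}

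\title{Undecidability of the subgroup membership problem\\ for $\SL(2,\C)$ and $\SL(2,\Q(s,t))$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that the subgroup membership problem for matrix groups over a field is undecidable already in dimension two. There are finitely generated groups $H\le G\le\SL(2,\Q(s,t))$ such that no algorithm decides whether a given element of~$G$ lies in~$H$. Hence such a pair exists in $\SL(2,\R)$, in $\SL(2,\C)$, and in $\SL(2,\Q_p)$. More generally, it exists over every field which has transcendence degree at least two in characteristic zero, or at least three in positive characteristic.

For Dixon's orbit and stabilizer problems one variable less is enough. We construct a finitely generated subgroup of $\GL(2,\Q(s))$ for which it is undecidable whether a given vector lies in a fixed orbit, and also whether a given vector has a nontrivial stabilizer. The proofs represent the computation of a reversible counter machine as a continued fraction expansion of a linear polynomial in~$s$. The subgroup membership problem for $\GL(2,\Q)$ remains open.
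\end{abstract}

\section{Introduction}\label{sec:intro}

Let $K$ be a field. The \emph{subgroup membership problem} for $\GL(d,K)$ takes invertible matrices $A,A_1,\ldots,A_m$ as input and asks whether $A$ lies in the group generated by $A_1,\ldots,A_m$. Mihailova~\cite{Mihailova} found a finitely generated subgroup with undecidable membership in the direct product of two free groups, and this product embeds in $\SL(4,\Z)$. Dimension one is decidable, as the groups involved are abelian. The problems for $\SL(3,\Z)$ and for $\SL(2,\Q)$ appear together as Problem~(MA3) in the list of Baumslag, Myasnikov, and Shpilrain~\cite{BMS}.

In dimension two, the results on groups have been positive. Subgroup membership in $\GL(2,\Z)$ is decidable in polynomial time~\cite{Lohrey}. It is decidable in fundamental groups of compact $3$-manifolds~\cite{FW}, and therefore in finitely generated torsion-free discrete subgroups of $\SL(2,\C)$. Even membership in rational subsets is decidable for the Baumslag--Solitar groups $\mathrm{BS}(1,q)\le\GL(2,\Q)$ by~\cite{CCZ}. Diekert, Potapov, and Semukhin~\cite{DPS} proved decidability for the flat rational subsets of $\GL(2,\Q)$ over $\GL(2,\Z)$. They asked about subgroup membership in the group generated by $\GL(2,\Z)$ and $\mat100p$, and they proposed to study membership problems in $\GL(2,K)$ for further fields. To our knowledge, no example of undecidable subgroup membership was known in dimension two over any field. Mihailova's construction is not available there: commutation is a transitive relation on the nonscalar matrices of $\GL(2,K)$. For the same reason $\GL(2,K)$ does not contain the right-angled Artin groups of cycles, whose membership problem Kazachkov~\cite{Kazachkov} recently proved undecidable.

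For semigroups the picture changed in 2026, when Quartz, Shevchenko, De~Sterck, and Liu~\cite{QSDL} proved that mortality is undecidable for $2\times2$ integer matrices. They simulate a counter machine by a monoid of M\"obius maps. An illegal move sends the current point into an error set, which no generator can leave. This argument cannot be used for a group, where the inverse of the illegal move is available too.

Our main result is Theorem~\ref{thm:member}. It provides fixed finitely generated groups $H\le G\le\SL(2,\Q(s,t))$, and a computable sequence of unipotent matrices $u_n\in G$, such that the set $\{n\mid u_n\in H\}$ is any prescribed nonempty recursively enumerable set. The same holds over $\F_p(r,s,t)$. Thus subgroup membership is undecidable in $\SL(2,K)$ whenever $K$ contains one of these fields, for instance for $K=\R$, $\C$, or $\Q_p$ (Corollary~\ref{cor:fields}). Over such fields, two is the least dimension in which the problem is undecidable.

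The second result concerns two problems posed by Dixon~\cite{Dixon}. The \emph{orbit problem} asks whether two vectors lie in the same orbit of a finitely generated matrix group. The \emph{stabilizer problem}, in its decision form, asks whether a vector is fixed by an element other than the identity. The orbit problem is undecidable for subgroups of $\GL(4,\Z)$ by~\cite{BMV}. The stabilizer problem was shown to be undecidable in dimension nine by Breuillard and Kocharyan~\cite{BK}, and in dimension four by Carvalho~\cite{Carvalho}. In Theorem~\ref{thm:orbit} we prove that both problems are undecidable for one fixed subgroup of $\GL(2,\Q(s))$. In contrast, the orbit problem for the powers of a single matrix is decidable over rational function fields in every dimension~\cite{HR}. Our method needs transcendental parameters, and it does not answer the question of~\cite{BMS,DPS} over~$\Q$ itself. Remark~\ref{rem:Q} explains the obstacle.

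The simulation is built on the identity
\begin{equation}\label{eq:cf}
(1+s)a \;=\; a+\frac{s(1+s)c}{(1+s)a'}\,,\qquad\text{where } a'=c/a .
\end{equation}
We read it as one step in an $s$-adic continued fraction expansion. The constant~$a$ stores the counters of a machine. It is removed as a partial quotient, and yet it survives, inverted and multiplied by~$c$, in the next complete quotient. The partial quotients are removed by groups of translations, and the coset of~$a$ selects the next numerator. In this way the expansion performs zero tests. Illegal moves are not forbidden. Instead, a ping-pong argument shows that every reduced word which connects two points runs along their two expansions.

Section~\ref{sec:pre} fixes the arithmetic data and puts counter machines into a reversible form. The ideas used there are known: prime exponents as counters go back to Minsky~\cite{Minsky} and Conway~\cite{Conway}, and a recorded history as a means to reversibility goes back to Bennett~\cite{Bennett} and Morita~\cite{Morita}. Section~\ref{sec:net} introduces networks of affine groups and proves the ping-pong lemma for them. The formalism is that of graphs of groups~\cite{Serre}. Section~\ref{sec:orbit} contains the simulation and the result on orbits and stabilizers. In Section~\ref{sec:member} we adjoin a second variable and pass from orbits to subgroup membership. The closest earlier step is in~\cite{Kazachkov}, where a centralizer extension leads from double cosets to subgroups. Section~\ref{sec:concl} lists the questions that remain. The only result that we use without proof, apart from textbook algebra, is the universality of two-counter machines.

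\section{Notation and preliminaries}\label{sec:pre}

We write $\N=\{0,1,2,\ldots\}$, and $S^*$ denotes the group of units of a ring~$S$. Let $S$ be an integral domain with fraction field~$E$. A matrix $\mat abcd\in\GL(2,E)$ acts on the projective line $\PP(E)=E\cup\{\infty\}$ as the \emph{M\"obius map} $z\mapsto(az+b)/(cz+d)$. Maps are composed from right to left. By $\PGL(2,S)$ we mean the group of M\"obius maps induced by $\GL(2,S)$; it is isomorphic to $\GL(2,S)/S^*$. We often use the same letter for a matrix and its map. The following fact is immediate:
\begin{equation}\label{eq:tri}
\begin{minipage}{0.84\textwidth}
if $X,Y\in\GL(2,S)$ and $X(\infty)=Y(\infty)$, then $X^{-1}Y$ is upper triangular, and its diagonal entries lie in~$S^*$.
\end{minipage}
\end{equation}

Let $H$ be a subgroup of a finitely generated group~$G$. The \emph{membership problem for $H$ in~$G$} asks whether a given word in the generators of~$G$ represents an element of~$H$. All our matrix groups are defined over rational function fields over $\Q$ or~$\F_p$, where arithmetic is effective. So it makes no difference whether an element of~$G$ is given as a word or as a matrix, because a word for a matrix in~$G$ can be found by search.

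\subsection{Rings and congruences}\label{sec:rings}

Throughout the paper, $D$ is either $\Z$ or a polynomial ring $\F_p[r]$, and $k$ is its fraction field. We fix pairwise non-associated primes $\pi_0,\ldots,\pi_4$ of~$D$. Their residue fields are finite. Hence there is an exponent $\nu\ge1$ such that the elements $\lambda_j=\pi_j^\nu$ satisfy
\[
\lambda_j\equiv1\pmod{\pi_i}\qquad(1\le j\le4,\quad 0\le i\le4,\quad i\ne j).
\]
For $D=\Z$ one may take $(\pi_0,\ldots,\pi_4)=(11,2,3,5,7)$ and $\nu=60$. For $m\in\Z^4$ we put $\lambda^m=\lambda_1^{m_1}\cdots\lambda_4^{m_4}$. The element $\lambda^m$ determines~$m$.

For $0\le j\le4$, let $L_j\le k^*$ be the group generated by the $\pi_i$ with $1\le i\le4$ and $i\neq j$. Let $A_j=D[L_j]$, and define
\[
M_0=\pi_0A_0,\qquad M_j=\pi_0\pi_jA_j\quad(1\le j\le4).
\]

\begin{lemma}\label{lem:cong}
The following assertions hold.
\begin{enumerate}
\item For $0\le j\le4$, both $A_j$ and $M_j$ are finitely generated modules over the subring of~$k$ generated by~$L_j$.
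\item We have $1\notin M_0$, and $\lambda^m\equiv1\pmod{M_0}$ for all $m\in\Z^4$.
\item For $1\le j\le4$, the elements $0,1,\lambda_j$ are pairwise incongruent modulo~$M_j$.
\item Let $1\le j\le4$ and $m\in\N^4$. Modulo~$M_j$ we have $\lambda^m\equiv1$ if $m_j=0$, and $\lambda^m\equiv\lambda_j$ if $m_j>0$.
\end{enumerate}
\end{lemma}

\begin{proof}
The ring $D$ is a finitely generated module over the subring generated by any one of its primes. This gives the first assertion. The element $\pi_0$ is still a prime in~$A_0$, and every $\lambda_j$ is a unit of~$A_0$ which is congruent to~$1$ modulo~$\pi_0$. This gives the second. For $j\ge1$, both $\pi_0$ and $\pi_j$ are primes in~$A_j$. As $\pi_0$ divides neither $1$ nor~$\lambda_j$, and $\pi_j$ does not divide $\lambda_j-1$, the third assertion follows. In the last one, the two sides of each congruence lie in~$D$, and they agree modulo~$\pi_0$ and modulo~$\pi_j$.
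\end{proof}

Let $s$ be an indeterminate. We put
\[
F=k(s)\qquad\text{and}\qquad R=A_0\big[s,\,s^{-1},\,(1+s)^{-1}\big].
\]
The ring $R$ is a localization of $D[s]$ and hence a unique factorization domain. Its group of units is generated by the finite group $D^*$ together with $\pi_1,\ldots,\pi_4$, $s$, and $1+s$. With the above choice for $D=\Z$ we have $R=\Z[\frac1{210}][s,s^{-1},(1+s)^{-1}]$.

\subsection{Counter machines and switching graphs}\label{sec:machines}

A \emph{two-counter machine} has finitely many states, among them an initial state~$q_0$ and a halting state~$q_h$, and two counters with values in~$\N$. Every state other than~$q_h$ carries one instruction. This is either ``increment counter~$j$ and go to~$q'$'' or ``if counter~$j$ is zero, go to~$q'$; otherwise decrement it and go to~$q''$''.

\begin{theorem}[{Minsky~\cite[Ch.~14]{Minsky}}]\label{thm:minsky}
For every recursively enumerable set $W\subseteq\N$ there is a two-counter machine which, started in~$q_0$ with the counters $(2^n,0)$, reaches $q_h$ if and only if $n\in W$.
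\end{theorem}

We need a model in which two branches of the control flow may meet only if a zero test tells them apart.

\begin{definition}\label{def:switch}
A \emph{switching graph} is a finite connected directed graph in which every edge~$\tau$ carries a vector $\delta(\tau)\in\Z^4$. There is one \emph{start vertex}, with no incoming edge and one outgoing edge~$\tau_0$. There is one \emph{stop vertex} $\vstop$, with one incoming and no outgoing edge. Each of the other vertices is of one of the following kinds, where $1\le j\le4$.
\begin{itemize}
\item A \emph{plain vertex} has one incoming and one outgoing edge.
\item A \emph{$j$-fork} has one incoming edge and two outgoing edges, called its zero exit and its positive exit.
\item A \emph{$j$-join} has one outgoing edge and two incoming edges, called its zero entry and its positive entry.
\end{itemize}
A \emph{position} is a pair $(\tau,m)$, where $\tau$ is an edge and $m\in\Z^4$. Let $v$ be the vertex at which $\tau$ ends. If $v\ne\vstop$, then the \emph{next position} is $(\tau',m+\delta(\tau'))$, where $\tau'$ is the edge leaving~$v$. At a $j$-fork, $\tau'$ is the zero exit if $m_j=0$, and the positive exit otherwise. The \emph{run on input~$n$} is the maximal sequence of consecutive positions which begins with $(\tau_0,(2^n,0,0,0))$. It is \emph{regular} if each of its positions $(\tau,m)$ satisfies the following two conditions: we have $m\in\N^4$; and if $\tau$ ends at a $j$-join, then $\tau$ is the zero entry if and only if $m_j=0$.
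\end{definition}

The next lemma is a variant of Morita's construction~\cite{Morita}. Counters $3$ and~$4$ take turns in holding the history of the computation.

\begin{lemma}\label{lem:switch}
Let $W\subseteq\N$ be nonempty and recursively enumerable. There is a switching graph~$\cS$ such that for every $n$ the run on input~$n$ is regular and repeats no position. The run reaches $\vstop$ if $n\in W$, and it is infinite otherwise. The edge $\tau_0$ is the zero entry of a join.
\end{lemma}

\begin{proof}
Take the machine from Theorem~\ref{thm:minsky}, and let $e_1,\ldots,e_4$ be the unit vectors of~$\Z^4$. We first draw a graph on the pairs $(q,\varepsilon)$, where $q$ is a state and $\varepsilon\in\{0,1\}$. An increment at~$q$ yields an edge from $(q,\varepsilon)$ to $(q',1-\varepsilon)$ with vector~$e_j$. A conditional decrement yields a zero exit to $(q',1-\varepsilon)$ with vector~$0$, and a positive exit to $(q'',1-\varepsilon)$ with vector~$-e_j$. We add an edge from $(q_h,1)$ to $(q_h,0)$, and an edge~$\tau_0$ from a new start vertex to $(q_0,0)$, both with vector~$0$. Then we delete everything that is not reachable from the start vertex. The pair $(q_h,0)$ remains, since $W\ne\emptyset$.

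Consider a remaining pair $(q,\varepsilon)$. It has $d\ge1$ incoming edges. Put $h=3+\varepsilon$ and $w=4-\varepsilon$. We replace the pair by a block which consists of $w$-joins $J_1,\ldots,J_d$, an $h$-fork~$T$, and a vertex~$X$. The block is wired as follows.
\begin{itemize}
\item The $i$-th incoming edge of $(q,\varepsilon)$ becomes the zero entry of~$J_i$.
\item The edge leaving $J_i$ has vector~$e_w$. It is the positive entry of $J_{i+1}$ if $i<d$, and it ends at~$T$ if $i=d$.
\item The positive exit of~$T$ has vector $-e_h$ and is the positive entry of~$J_1$. The zero exit of~$T$ has vector~$0$ and ends at~$X$.
\item The outgoing edges of $(q,\varepsilon)$ now start at~$X$. Accordingly, $X$ is a plain vertex, a $1$-fork, a $2$-fork, or, for $(q_h,0)$, the stop vertex.
\end{itemize}

Suppose that the block is entered with $m\in\N^4$ and $m_w=0$. The first join is passed through its zero entry. Afterwards counter~$w$ is positive, and all further joins of the block are passed through their positive entries. Each return from $T$ to~$J_1$ decrements counter~$h$. So $X$ is reached after finitely many moves, with counter~$h$ equal to zero and with counters $1$ and~$2$ unchanged. In the next block the roles of $h$ and~$w$ are exchanged, and our supposition holds again. It also holds in the first position. By induction, the run is regular and follows the machine on counters $1$ and~$2$.

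In a regular run a position $(\tau',m')$ determines the preceding position $(\tau,m)$. Indeed, $m=m'-\delta(\tau')$, and $\tau$ ends where $\tau'$ starts; if that vertex is a join, then $m$ determines the entry. The edge~$\tau_0$ occurs in the first position only. Therefore no position is repeated.
\end{proof}

\section{Networks of affine groups}\label{sec:net}

In this section we describe a class of finitely generated subgroups of $\PGL(2,R)$. Each of them comes with a deterministic expansion of the points of $\PP(F)$, and Lemma~\ref{lem:shape} shows that this expansion controls orbits and stabilizers.

For $a\in k$, let $\Delta(a)\subseteq\PP(F)$ be the set of rational functions which take the value~$a$ at $s=0$. For $0\le j\le4$ let
\[
V_j=\Big\{\,z\mapsto \ell z+\frac{1-\ell}{s}+\mu\ \Big|\ \ell\in L_j,\ \mu\in M_j\Big\}\subseteq\PGL(2,R).
\]
The product of the maps with parameters $(\ell,\mu)$ and $(\ell',\mu')$ has the parameters $(\ell\ell',\mu+\ell\mu')$. Hence $V_j$ is a group isomorphic to $M_j\rtimes L_j$, and it is finitely generated by Lemma~\ref{lem:cong}. Only its translations will take part in the simulation. The maps with $\ell\ne1$ are needed for finite generation, and the term $(1-\ell)/s$ keeps them from interfering, as the next lemma shows.

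\begin{lemma}\label{lem:transl}
Let $b\in V_j$ and $a,a'\in k$. If $b\Delta(a)$ meets $\Delta(a')$, then $a'-a\in M_j$, and $b$ is the translation $z\mapsto z+a'-a$.
\end{lemma}

\begin{proof}
Let $z\in\Delta(a)$, and let $(\ell,\mu)$ be the parameters of~$b$. If $\ell\ne1$, then $b(z)$ has a pole at $s=0$. If $\ell=1$, then $b(z)\in\Delta(a+\mu)$.
\end{proof}

\begin{definition}\label{def:net}
A \emph{network} $\cN$ is a finite connected graph in which every edge~$\tau$ has a reverse edge $\ov\tau\ne\tau$, together with the following data.
\begin{itemize}
\item Each vertex~$v$ has a \emph{type} $j\in\{0,\ldots,4\}$. We write $V_v=V_j$ and $M_v=M_j$.
\item Each edge~$\tau$ has a \emph{port} $\alpha(\tau)\in D$. The ports of distinct edges starting at the same vertex~$v$ are incongruent modulo~$M_v$.
\item Each edge~$\tau$ has a \emph{weight} $\sigma(\tau)=\sigma(\ov\tau)\in R^*$ which vanishes at $s=0$.
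\end{itemize}
We put $\Delta_\tau=\Delta(\alpha(\tau))$ and
\[
g_\tau(z)=\alpha(\ov\tau)+\frac{\sigma(\tau)}{z-\alpha(\tau)}.
\]
\end{definition}

The map $g_\tau$ is given by a matrix over~$R$ with determinant $-\sigma(\tau)$. So $g_\tau\in\PGL(2,R)$, and clearly $g_{\ov\tau}=g_\tau^{-1}$. If $z\notin\Delta_\tau$, then $1/(z-\alpha(\tau))$ has no pole at $s=0$. Therefore
\begin{equation}\label{eq:ping}
z\notin\Delta_\tau\quad\Longrightarrow\quad g_\tau(z)\in\Delta_{\ov\tau}.
\end{equation}
If $\tau$ and $\tau'$ start at~$v$ and $b\in V_v$, then Lemma~\ref{lem:transl} and the condition on ports give
\begin{equation}\label{eq:pong}
b\Delta_\tau\cap\Delta_{\tau'}\ne\emptyset\quad\Longrightarrow\quad b=1\ \text{ and }\ \tau=\tau'.
\end{equation}

A \emph{path} of length $N\ge0$ from $v_0$ to~$v_N$ is a sequence $P=(b_0,\tau_1,b_1,\ldots,\tau_N,b_N)$, where $\tau_l$ is an edge from $v_{l-1}$ to~$v_l$ and $b_l\in V_{v_l}$. Its \emph{label} is
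\[
g(P)=b_N\,g_{\tau_N}\cdots b_1\,g_{\tau_1}\,b_0 .
\]
The path is \emph{reduced} if there is no $0<l<N$ with $b_l=1$ and $\tau_{l+1}=\ov{\tau_l}$. If there is such an~$l$, then we can delete $\tau_l,b_l,\tau_{l+1}$ and merge the two adjacent group elements. Hence every path can be replaced by a reduced one with the same endpoints and the same label.

\begin{lemma}\label{lem:fg}
The labels of the paths from a vertex~$o$ to itself form a finitely generated subgroup $H(\cN,o)$ of $\PGL(2,R)$.
\end{lemma}

\begin{proof}
Paths can be concatenated and reversed, so the labels form a group. For every vertex~$v$ choose the label $h_v$ of a path from $o$ to~$v$, with $h_o=1$. The group is generated by the finitely generated groups $h_v^{-1}V_vh_v$ and the elements $h_w^{-1}g_\tau h_v$, where $\tau$ is an edge from $v$ to~$w$.
\end{proof}

\begin{definition}\label{def:step}
A \emph{configuration} is a pair $(v,z)$ of a vertex and a point $z\in\PP(F)$. Suppose that $b(z)\in\Delta_\tau$ for some $b\in V_v$ and some edge~$\tau$ from $v$ to~$w$. Then we say that a \emph{step along~$\tau$} leads from $(v,z)$ to $(w,\,g_\tau b(z))$.
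\end{definition}

By~\eqref{eq:pong}, the pair $(b,\tau)$ is determined by $(v,z)$ if it exists. Thus every configuration begins a unique maximal sequence of steps, which we call its \emph{trajectory}. A trajectory may be finite, even of length zero.

\begin{lemma}\label{lem:shape}
Let $P=(b_0,\tau_1,\ldots,\tau_N,b_N)$ be a reduced path with vertices $v_0,\ldots,v_N$. Let $z\in\PP(F)$ and $z'=g(P)(z)$. Then there are an index $0\le i\le N$ and a point $z_i$ with the following properties.
\begin{enumerate}
\item The trajectory of $(v_0,z)$ begins with $i$ steps along $\tau_1,\ldots,\tau_i$, which lead to $(v_i,z_i)$.
\item The trajectory of $(v_N,z')$ begins with $N-i$ steps along $\ov{\tau_N},\ldots,\ov{\tau_{i+1}}$, which lead to $(v_i,b_i(z_i))$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $z_0=z$ and $z_l=g_{\tau_l}b_{l-1}(z_{l-1})$, so that $z'=b_N(z_N)$. Let $i\le N$ be maximal such that $b_{l-1}(z_{l-1})\in\Delta_{\tau_l}$ for all $1\le l\le i$. The first property holds by the definition of a step.

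We claim that $z_l\in\Delta_{\ov{\tau_l}}$ for all $i<l\le N$. For $l=i+1$ this follows from the maximality of~$i$ and~\eqref{eq:ping}. Suppose that it holds for some $l<N$. The edges $\ov{\tau_l}$ and $\tau_{l+1}$ both start at~$v_l$. Since $P$ is reduced, \eqref{eq:pong} shows that $b_l(z_l)\notin\Delta_{\tau_{l+1}}$. By~\eqref{eq:ping} the claim holds for $l+1$.

Now let $i<l\le N$. The element $b_l^{-1}$ moves $b_l(z_l)$ into $\Delta_{\ov{\tau_l}}$. So a step along $\ov{\tau_l}$ leads from $(v_l,b_l(z_l))$ to $(v_{l-1},b_{l-1}(z_{l-1}))$. These steps, for $l=N,\ldots,i+1$, give the second property.
\end{proof}

\section{The orbit and stabilizer problems for $\GL(2,k(s))$}\label{sec:orbit}

This section is devoted to the following theorem. Recall that $R$ is a subring of $\Q(s)$ or of $\F_p(r,s)$.

\begin{theorem}\label{thm:orbit}
Let $W\subseteq\N$ be nonempty and recursively enumerable. There are a finitely generated group $\Gamma\le\GL(2,R)$, a vector $\mathbf y\in R^2$, and a computable sequence of vectors $\mathbf x_n\in R^2$ such that the following conditions are equivalent for every $n\in\N$.
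\begin{enumerate}
\item $n\in W$.
\item Some element of~$\Gamma$ maps $\mathbf x_n$ to~$\mathbf y$.
\item Some element of~$\Gamma$ maps the line $F\mathbf x_n$ to the line $F\mathbf y$.
\item The stabilizer of $\mathbf x_n$ in~$\Gamma$ is nontrivial.
\end{enumerate}
In particular, if $W$ is not recursive, then the orbit problem and the stabilizer problem for~$\Gamma$ are undecidable.
\end{theorem}

We fix $W$ and the switching graph~$\cS$ from Lemma~\ref{lem:switch}. In Section~\ref{sec:build} we turn $\cS$ into a network, and in Section~\ref{sec:sim} we determine the orbits and stabilizers that matter. The theorem is proved in Section~\ref{sec:prooforbit}.

\subsection{The network of a switching graph}\label{sec:build}

We subdivide every edge~$\tau$ of~$\cS$ by a new vertex, its \emph{relay}, into a first half $\tau^1$ and a second half~$\tau^2$. Then we add the reverses of all edges. Types and ports are assigned by the table below. The last column gives the port of an edge which leaves the vertex in the direction of~$\cS$. The middle column gives the port of the reverse of an edge which enters it.
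\begin{center}
\renewcommand{\arraystretch}{1.2}
\begin{tabular}{l|c|l|l}
vertex & type & entries & exits\\\hline
start, stop, plain, relay & $0$ & $0$ & $1$\\
$j$-fork & $j$ & $0$ & zero: $1$,\quad positive: $\lambda_j$\\
$j$-join & $j$ & zero: $-1$,\quad positive: $-\lambda_j$ & $0$
\end{tabular}
\end{center}
By Lemma~\ref{lem:cong}, the ports at each vertex are pairwise incongruent. The weights are
\[
\sigma(\tau^1)=s(1+s),\qquad
\sigma(\tau^2)=\begin{cases}
s(1+s)\,\lambda^{\delta(\tau)}&\text{if $\tau$ does not end at $\vstop$,}\\
s\,\lambda^{\delta(\tau)}&\text{if $\tau$ ends at $\vstop$.}
\end{cases}
\]
This defines a network~$\cN$. For an edge~$\tau$ of~$\cS$ we abbreviate its exit port $\alpha(\tau^1)$ by $\mathrm{out}(\tau)$, and its entry port $\alpha(\ov{\tau^2})$ by $\mathrm{in}(\tau)$.

Let $(\tau,m)$ be a position, and let $\tau$ end at~$v$. The \emph{code} of the position is the configuration
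\[
\big(v,\ \mathrm{in}(\tau)+(1+s)\lambda^m\big)\quad\text{if }v\ne\vstop,
\qquad\qquad
(\vstop,\ \lambda^m)\quad\text{if }v=\vstop .
\]
Let $o$ be the join at which $\tau_0$ ends. The first position of the run on input~$n$ has the code $(o,x_n)$, where
\[
x_n=(1+s)\lambda_1^{2^n}-1 .
\]

\begin{lemma}\label{lem:sim}
Let $(\tau,m)$ and $(\tau',m')$ be consecutive positions in a regular run. Two steps lead from the code of $(\tau,m)$ to the code of $(\tau',m')$. The intermediate configuration consists of the relay of~$\tau'$ and the point $(1+s)\lambda^{-m}$.
\end{lemma}

\begin{proof}
Let $\tau$ end at~$v$, and put $a=\lambda^m$. We have
\[
\mathrm{in}(\tau)+a\equiv\mathrm{out}(\tau')\pmod{M_v}.
\]
At a plain vertex this is the second assertion of Lemma~\ref{lem:cong}. At a fork it follows from the fourth assertion and the choice of~$\tau'$. At a join it follows from the fourth assertion and the regularity of the run. Consequently, a translation in~$V_v$ moves the point $\mathrm{in}(\tau)+(1+s)a$ to $\mathrm{out}(\tau')+sa$. This point lies in $\Delta(\mathrm{out}(\tau'))$. So there is a step along the first half of~$\tau'$, and it produces the point
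\[
\frac{s(1+s)}{sa}=(1+s)a^{-1}
\]
at the relay. Since $a^{-1}\equiv1\pmod{M_0}$, a translation in~$V_0$ moves it to $1+sa^{-1}\in\Delta(1)$. So there is a step along the second half of~$\tau'$. If $\tau'$ does not end at $\vstop$, then this step produces
\[
\mathrm{in}(\tau')+\frac{s(1+s)\lambda^{\delta(\tau')}}{sa^{-1}}=\mathrm{in}(\tau')+(1+s)\lambda^{m'} .
\]
If $\tau'$ ends at $\vstop$, then $\mathrm{in}(\tau')=0$ and the factor $1+s$ is absent, so the result is $\lambda^{m'}$.
\end{proof}

\subsection{Orbits and stabilizers of the codes}\label{sec:sim}

Let $H_0=H(\cN,o)$. We fix the label~$h$ of some path in~$\cN$ from $\vstop$ to~$o$, and we put $y=h(1)$.

\begin{proposition}\label{prop:H0}
The stabilizer of~$y$ in~$H_0$ is trivial. Moreover, $x_n\in H_0(y)$ if and only if $n\in W$.
\end{proposition}

\begin{proof}
The only edge of~$\cN$ starting at $\vstop$ has port~$0$, and $1\notin M_0$. By Lemma~\ref{lem:transl}, the trajectory of $(\vstop,1)$ has length zero.

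Let $g\in H_0$ fix~$y$. Then $h^{-1}gh$ is the label of a reduced path from $\vstop$ to itself, and it fixes~$1$. By Lemma~\ref{lem:shape} this path has length zero. So $h^{-1}gh\in V_0$, and Lemma~\ref{lem:transl} yields $g=1$.

We have $x_n\in H_0(y)$ if and only if the label of some path from $o$ to $\vstop$ maps $x_n$ to~$1$. Let $n\in W$. By Lemma~\ref{lem:sim}, the trajectory of $(o,x_n)$ reaches a configuration $(\vstop,\lambda^m)$. The translation by $1-\lambda^m$ belongs to~$V_0$, and so there is such a path. Conversely, suppose that there is such a path. We may assume that it is reduced. In Lemma~\ref{lem:shape} we must have $i=N$, as $(\vstop,1)$ admits no step. Hence the trajectory of $(o,x_n)$ visits $\vstop$. For $n\notin W$ this is impossible: by Lemma~\ref{lem:sim} the trajectory then follows an infinite run, and it visits only relays and vertices of that run.
\end{proof}

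For the stabilizer problem we enlarge $\cN$ to a network~$\cN^+$. We add a vertex of type~$0$, an edge~$\theta$ from $\vstop$ to this vertex, and its reverse. We let $\alpha(\theta)=1$, $\alpha(\ov\theta)=0$, and $\sigma(\theta)=s$. Thus $g_\theta(z)=s/(z-1)$. Put $H^+=H(\cN^+,o)$; this group contains~$H_0$.

\begin{proposition}\label{prop:Hplus}
The stabilizer of~$y$ in~$H^+$ contains a conjugate of the translation $z\mapsto z+\pi_0$ by an element of $\PGL(2,R)$. If $n\notin W$, then the stabilizer of $x_n$ in~$H^+$ is trivial.
\end{proposition}

\begin{proof}
The map $g_\theta h^{-1}$ is the label of a path from $o$ to the new vertex, and it sends $y$ to~$\infty$. The translation by $\pi_0$ lies in~$V_0$ and fixes~$\infty$. This proves the first statement.

Let $n\notin W$. Steps in~$\cN$ are steps in~$\cN^+$, so the trajectory of $(o,x_n)$ is the same in both networks. By Lemma~\ref{lem:sim}, each of its configurations has the form $(v,\,e+(1+s)a)$, where $a\in k^*$ and $e$ is a port at~$v$.

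We claim the following. If the configurations after $i$ and after $i'$ steps are $(v,z)$ and $(v,b(z))$ with $b\in V_v$, then $b=1$ and $i=i'$. To see this, write $z=e+(1+s)a$ and $b(z)=e'+(1+s)a'$. By Lemma~\ref{lem:transl}, $b$ is the translation by a constant $\mu\in M_v$. Comparing coefficients gives $a=a'$ and $e'=e+\mu$. Distinct ports are incongruent, so $\mu=0$ and $b=1$. The two configurations are therefore equal, and so are their successors. Relays occur exactly after an odd number of steps. Passing to the successors if necessary, we may assume that both configurations are codes. A code determines its position, because $a$ determines the counters and $e$ determines the edge. As the run repeats no position, we obtain $i=i'$.

Now let $P$ be a reduced path of length~$N$ from $o$ to~$o$ whose label fixes~$x_n$. We apply Lemma~\ref{lem:shape} with $z=z'=x_n$. The claim gives $b_i=1$ and $i=N-i$. If $i\ge1$, then the $i$-th step of the trajectory goes along $\tau_i$ and also along $\ov{\tau_{i+1}}$. This contradicts the fact that $P$ is reduced. Hence $N=0$, and $g(P)=b_0=1$.
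\end{proof}

\subsection{Proof of Theorem~\ref{thm:orbit}}\label{sec:prooforbit}

Choose a matrix in $\GL(2,R)$ which induces~$h$, and call it $h$ again. Define
\begin{equation}\label{eq:Cn}
C_n=\mat{1+s}{-1}{0}{1}\mat{\lambda_1}{0}{0}{1}^{2^n}\mat1110
\qquad\text{and}\qquad
C=h\mat1110 .
\end{equation}
These matrices lie in $\GL(2,R)$, and we have $C_n(\infty)=x_n$ and $C(\infty)=y$. Let $\mathbf x_n$ and $\mathbf y$ be their first columns. Let $\Gamma$ be the preimage of $H^+$ in $\GL(2,R)$. It is finitely generated, because $H^+$ and $R^*$ are.

Suppose that $n\in W$. By Proposition~\ref{prop:H0}, some $X\in\Gamma$ maps the point $x_n$ to~$y$. By~\eqref{eq:tri} we have $X\mathbf x_n=\omega\mathbf y$ for some $\omega\in R^*$. Since $\Gamma$ contains the scalar~$\omega$, the second condition holds, and hence the third. By Proposition~\ref{prop:Hplus}, the group $\Gamma$ contains a unipotent matrix $U\ne1$ which fixes the line $F\mathbf y$. A unipotent matrix fixes every vector on an invariant line. So $X^{-1}UX$ fixes $\mathbf x_n$, and the fourth condition holds.

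Suppose that $n\notin W$. By Proposition~\ref{prop:Hplus}, the stabilizer of $x_n$ in~$H^+$ is trivial and that of~$y$ is not. So the two points lie in different orbits, and the second and third conditions fail. A matrix in~$\Gamma$ which fixes $\mathbf x_n$ is a scalar, and hence it is the identity. So the fourth condition fails as well. \qed

\begin{corollary}\label{cor:product}
There are two finitely generated subgroups of $\GL(2,k(s))$ such that membership in their product is undecidable.
\end{corollary}

\begin{proof}
Let $T$ be the group of upper triangular matrices in $\GL(2,R)$. The group $R^*$ is finitely generated, and by Lemma~\ref{lem:cong} the ring $R$ is a finitely generated module over the subring generated by~$R^*$. Hence $T$ is finitely generated. By~\eqref{eq:tri} and Theorem~\ref{thm:orbit}, we have $C^{-1}C_n\in(C^{-1}\Gamma C)\,T$ if and only if $n\in W$.
\end{proof}

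\section{The membership problem for $\SL(2,k(s,t))$}\label{sec:member}

We now come to the main result. Let $t$ be a second indeterminate.

\begin{theorem}\label{thm:member}
Let $W\subseteq\N$ be nonempty and recursively enumerable. There are finitely generated groups $H\le G\le\SL(2,R[t])$ and a computable sequence of unipotent matrices $u_n\in G$ such that
\[
u_n\in H\iff n\in W .
\]
In particular, if $W$ is not recursive, then the membership problem for $H$ in~$G$ is undecidable.
\end{theorem}

\begin{corollary}\label{cor:fields}
Let $K$ be a field which has transcendence degree at least two over~$\Q$, or at least three over~$\F_p$. Then there are finitely generated groups $H\le G\le\SL(2,K)$ such that the membership problem for $H$ in~$G$ is undecidable, and the distortion of $H$ in~$G$ has no computable upper bound. This applies to $\R$, $\C$, $\Q_p$, and $\F_p((x))$.
\end{corollary}

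\begin{proof}
The field $K$ contains a copy of $\Q(s,t)$ or of $\F_p(r,s,t)$, so Theorem~\ref{thm:member} applies. The word problem of~$G$ is decidable. A computable bound on the distortion would therefore reduce membership to a finite search. The four fields listed are uncountable, so they have infinite transcendence degree.
\end{proof}

Theorem~\ref{thm:member} follows from Proposition~\ref{prop:H0} by a reduction that does not depend on the particular group~$H_0$. We give this reduction first.

\subsection{From orbits to subgroups}\label{sec:reduction}

Let $S$ be an infinite integral domain whose group of units is finitely generated, and let $E$ be its fraction field. In $\PGL(2,S[t])$ we consider the maps
\[
u(z)=z+t\qquad\text{and}\qquad d_\omega(z)=\omega z+(1-\omega)t^2\quad(\omega\in S^*).
\]
Let $B$ be the group that they generate. It is finitely generated, because $\omega\mapsto d_\omega$ is a homomorphism. It contains the translations $d_\omega u\,d_\omega^{-1}\colon z\mapsto z+\omega t$. Each of its elements has the form
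\begin{equation}\label{eq:B}
z\mapsto\omega z+(1-\omega)t^2+\mu t\qquad(\omega\in S^*,\ \mu\in S),
\end{equation}
since the maps of this form constitute a group.

\begin{proposition}\label{prop:reduction}
Let $H_1$ be a subgroup of $\PGL(2,S)$ in which the stabilizer of $\infty$ is trivial. For every $c\in\PGL(2,S)$ we have
\[
c\,u\,c^{-1}\in\langle H_1,B\rangle\iff c(\infty)\in H_1(\infty).
\]
\end{proposition}

\begin{proof}
Suppose that $c(\infty)=g(\infty)$ with $g\in H_1$. By~\eqref{eq:tri}, the map $g^{-1}c$ is affine with a slope $\omega\in S^*$. It conjugates $u$ to the translation by $\omega t$, which lies in~$B$. Hence $cuc^{-1}\in gBg^{-1}\subseteq\langle H_1,B\rangle$.

For the converse, let $\rho\colon\PP(E(t))\to\PP(E)$ be the evaluation at $t=\infty$. It commutes with all M\"obius maps that have coefficients in~$E$. If $b\in B$ is not the identity, then $\omega\ne1$ or $\mu\ne0$ in~\eqref{eq:B}. Therefore
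\begin{equation}\label{eq:Bping}
\rho(z)\ne\infty\quad\Longrightarrow\quad\rho(b(z))=\infty .
\end{equation}
Write $cuc^{-1}=g_0b_1g_1\cdots b_Ng_N$ with $g_l\in H_1$ and $b_l\in B$, where $N$ is minimal. Then all $b_l$ differ from~$1$, and so do the $g_l$ with $0<l<N$. As $E$ is infinite, we can choose $z\in E$ with
\[
c^{-1}(z)\ne\infty,\qquad g_N(z)\ne\infty,\qquad g_0(z)\ne c(\infty).
\]
The first condition gives $\rho(cuc^{-1}(z))=c(\infty)$. The third condition now excludes $N=0$. By the second condition and~\eqref{eq:Bping}, we have $\rho(b_Ng_N(z))=\infty$. For $0<l<N$ the map $g_l$ does not fix~$\infty$, and so~\eqref{eq:Bping} applies again to~$b_l$. By induction we obtain $\rho(b_1g_1\cdots b_Ng_N(z))=\infty$. Thus $c(\infty)=g_0(\infty)$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:member}}\label{sec:proofmember}

We use the group $H_0$ from Section~\ref{sec:sim} and the matrices $C_n$ and~$C$ from~\eqref{eq:Cn}. Let $S=R$, $H_1=C^{-1}H_0C$, and $c_n=C^{-1}C_n$. By Proposition~\ref{prop:H0}, the stabilizer of $\infty$ in~$H_1$ is trivial, and $c_n(\infty)\in H_1(\infty)$ if and only if $n\in W$. Define
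\[
u_n=c_n\mat1t01c_n^{-1}\in\SL(2,R[t]).
\]
This sequence is computable. Let $\ov H=\langle H_1,B\rangle$. Let $\ov G\le\PGL(2,R[t])$ be generated by $\ov H$, by $C$, and by the three matrices $\mat{1+s}{-1}01$, $\mat{\lambda_1}001$, and $\mat1110$. Both groups are finitely generated. The M\"obius map of $u_n$ lies in $\ov G$ for every~$n$. By Proposition~\ref{prop:reduction}, it lies in $\ov H$ if and only if $n\in W$.

It remains to pass to matrices of determinant one. Put $K=k(s,t)$, and let $H$ and~$G$ be the preimages of $\ov H$ and $\ov G$ in $\SL(2,K)$. Then $u_n\in G$ for all~$n$, and $u_n\in H$ if and only if $n\in W$. The determinant induces a homomorphism from $\ov G$ to $K^*/(K^*)^2$. Its image is a finitely generated abelian group of exponent at most two, and so it is finite. Its kernel is the image of~$G$ in $\ov G$. Having finite index, this kernel is finitely generated. Hence $G$ is finitely generated, and the same argument applies to~$H$.

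Finally, every element of~$G$ has the form $\kappa^{-1}X$, where $X\in\GL(2,R[t])$, $\kappa\in K^*$, and $\kappa^2=\det X$. Since $R[t]$ is a unique factorization domain and $\det X$ is one of its units, $\kappa$ is a unit of $R[t]$ too. Therefore $G\le\SL(2,R[t])$. \qed

\begin{remark}\label{rem:Q}
The construction does not survive the substitution of a rational number for~$s$. For $D=\Z$, the group $V_0$ contains all translations by a nonzero ideal of $\Z[\frac1{210}]$. After the substitution, two neighboring vertex groups of type~$0$ contain, in a suitable basis, the upper and the lower elementary matrices over some nonzero ideal of this ring. These generate a subgroup of finite index in $\SL(2,\Z[\frac1{210}])$ by~\cite{Vaserstein,Liehl}. Such a subgroup is far from being the free product of the two unipotent groups, and Lemma~\ref{lem:shape} has no counterpart for it. \hfill$\diamond$
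\end{remark}

\section{Conclusion and open problems}\label{sec:concl}

Two-dimensional matrix groups over a field can have an undecidable subgroup membership problem, although they contain no direct product of nonabelian free groups. The examples are generated by finitely many conjugates of metabelian groups and finitely many further M\"obius maps. In the proof, the ring $D$ holds the counters, the variable~$s$ makes the expansion deterministic, and the variable~$t$ converts orbits into subgroups.

Define the Kronecker dimension of a field as its transcendence degree over the prime field, increased by one in characteristic zero. In dimension two we then have the following undecidability results.
\begin{itemize}
\item From Kronecker dimension two on: the orbit problem, the stabilizer problem, and membership in a product of two finitely generated subgroups.
\item From Kronecker dimension three on: the subgroup membership problem.
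\end{itemize}
Over fields of Kronecker dimension zero all finitely generated matrix groups are finite. The global fields have Kronecker dimension one, and none of our undecidability results applies to them.

\subsubsection*{Open problems}
\begin{itemize}
\item Is subgroup membership decidable in $\GL(2,\Q)$, or in $\GL(2,\Z[1/p])$ for a prime~$p$? By Remark~\ref{rem:Q}, an undecidability proof would need different vertex groups.
\item Is subgroup membership decidable in $\GL(2,\Q(t))$ or in $\GL(2,\F_p(s,t))$?
\item Is the orbit problem on $\PP(\Q)$ decidable for finitely generated subgroups of $\GL(2,\Q)$? By Proposition~\ref{prop:reduction}, a single undecidable orbit with trivial stabilizers would make subgroup membership undecidable in $\GL(2,\Q(t))$.
\item Can the subgroup $H$ in Corollary~\ref{cor:fields} be chosen to be free? Can $G$ be chosen inside the compact group $\mathrm{SU}(2)$?
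\end{itemize}

\end{document}
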